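\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}\newcommand{\Par}{\mathbb P}
\newcommand{\Ec}{\mathcal E}\newcommand{\Oc}{\mathcal O}\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}\newcommand{\Gc}{\mathcal G}\newcommand{\Lc}{\mathcal L}
\newcommand{\Hc}{\mathcal H}\newcommand{\Tc}{\mathcal T}
\newcommand{\Df}{\mathfrak D}\newcommand{\MT}{\mathbf C}\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
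\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}

\title{Class Field Towers, Joints, and Nearly Maximal Loss\\ in the Mizohata--Takeuchi Conjecture on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the local Mizohata--Takeuchi inequality for the sphere in $\R^n$ fails by a factor $R^{1-Cn^{-1/5}\log^3n}$, where the trivial upper bound is $R$. When only lines normal to the Fourier support are counted, it fails by $R^{1-Cn^{-1}\log^2n}$. In that form, the power of $R$ which Carbery--Iliopoulou--Wang save over the trivial bound is therefore optimal up to a factor $C\log^2n$. Both results also hold for the paraboloid, and in the second form the exponent tends to $1$ uniformly over all smooth curved hypersurfaces. The counterexamples are Gaussian superpositions of lattice measures, indexed by joints configurations over the residue fields of a number field of large degree.
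\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

Let $\Sigma\subseteq\R^n$ be a compact smooth hypersurface, possibly with boundary, and write $e(s)=e^{2\pi is}$. The \textit{extension operator} of $\Sigma$, and the \textit{X-ray transform} of a weight $w$ along a line $\ell$, are
\[
\Ec_\Sigma f(x)=\int_\Sigma e(x\cdot\zeta)f(\zeta)\,d\sigma(\zeta),\qquad Xw(\ell)=\int_\ell w .
\]
Let $\MT_\Sigma(R)$ be the least constant for which
\begin{equation}\label{eq:MT}
\int|\Ec_\Sigma f|^2w\le\MT_\Sigma(R)\,\sup_\ell Xw(\ell)\,\norm f_{L^2(\Sigma)}^2
\end{equation}
holds for all $f$ and all weights $w$ supported in the ball $B_R$. Define $\MT^\perp_\Sigma(R)$ in the same way, with the supremum restricted to lines parallel to a normal of $\Sigma$ at a point of $\supp f$. Then $\MT_\Sigma\le\MT_\Sigma^\perp$, and $\MT_\Sigma^\perp$ is in turn a lower bound for the constant in the extension form of Stein's conjecture (see \cite{Ste,CIW}).

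The Mizohata--Takeuchi conjecture, formulated for the sphere in \cite{BRV}, asserted that $\MT_\Sigma(R)\lesssim1$. The Agmon--H\"ormander trace inequality gives the trivial bound $\MT_\Sigma(R)\lesssim R$. For strictly convex $\Sigma$ of nonvanishing curvature, Carbery--Iliopoulou--Wang \cite[Theorem 1.2]{CIW} proved
\begin{equation}\label{eq:CIW}
\MT_\Sigma(R)\le\MT^\perp_\Sigma(R)\lesssim_\epsilon R^{1-\frac2{n+1}+\epsilon}.
\end{equation}

Cairo \cite{Cai} refuted the conjecture with a logarithmic loss. Cairo--Zhang \cite{CZ} obtained the loss $R^{\frac{n-1}{n-1+k}-\epsilon}$ on a dense set of $C^k$ hypersurfaces, and Fenves \cite{Fen} used random lattices to sharpen the error term and to show that this loss is generic. These constructions bend the surface to fit a lattice. They do not apply to a prescribed surface, and their exponent tends to $0$ with increasing smoothness. Very recently, Cairo--Fenves--Kova\v c--Oliveira--Zakharov--Zhang \cite{CFKOZZ} used number fields to prove $\MT_\Sigma(R)\gtrsim R^{\alpha}$ for every smooth nonflat $\Sigma$. Their example is planar, and $\alpha$ is a small constant independent of $n$. This leaves almost the whole range between $0$ and the exponent in \eqref{eq:CIW} open for the sphere.

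Our first result is that in high dimensions the truth is at the top of this range. Let $\Par^{n-1}=\{(\xi,-|\xi|^2/2):\xi\in\R^{n-1},\ |\xi|\le1\}$.

\begin{thm}\label{thm:all}
There is an absolute constant $C$ such that, for all sufficiently large $n$, for $\Sigma=\Sph^{n-1}$ or $\Sigma=\Par^{n-1}$, and for all $R\gg_n1$,
\[
\MT_\Sigma(R)\gtrsim R^{\,1-Cn^{-1/5}\log^3n}.
\]
\end{thm}

In particular, there is no $\alpha<1$ for which \eqref{eq:MT} holds with loss $R^\alpha$ on spheres of every dimension. Our second result concerns $\MT^\perp$, the quantity estimated in \eqref{eq:CIW}. Here we determine the distance from the exponent to $1$, up to logarithms.

\begin{thm}\label{thm:normal}
There is an absolute constant $C$ such that, for all sufficiently large $n$, for $\Sigma=\Sph^{n-1}$ or $\Sigma=\Par^{n-1}$, and for all $R\gg_n1$,
\[
\MT^\perp_\Sigma(R)\gtrsim R^{\,1-Cn^{-1}\log^2n}.
\]
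Consequently $\alpha^\perp=\limsup_{R\to\infty}\log\MT_\Sigma^\perp(R)/\log R$ satisfies
\[
\frac2{n+1}\le1-\alpha^\perp\le\frac{C\log^2n}n .
\]
\end{thm}

For $\MT^\perp$, and hence for Stein's conjecture, nearly maximal loss requires no arithmetic structure on $\Sigma$.

\begin{thm}\label{thm:smooth}
For every $\epsilon>0$ there is $n_0$ with the following property. If $n\ge n_0$ and $\Sigma\subseteq\R^n$ is a compact $C^\infty$ hypersurface whose Gaussian curvature is not identically zero, then $\MT^\perp_\Sigma(R)\gtrsim R^{1-\epsilon}$ for all $R\gg_\Sigma1$.
\end{thm}

We take two ideas from earlier counterexamples. The first is to restrict a periodic function on a high-dimensional space to $\R^n$, as in \cite{CZ,Fen}. The second is to multiply small local gains over the places of a tower of number fields, as in the disproof of the unit distance conjecture (see \cite{ABG,Saw}) and in \cite{CFKOZZ}. The new ingredients are a local construction at finite places, based on configurations of isotropic lines (Sections \ref{sec:webs} and \ref{sec:main}), and a multiscale Gaussian argument which removes the rich lines (Section \ref{sec:gauss}).

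\subsection{Remaining questions}

We do not determine the exact exponent in any fixed dimension, and our bounds are empty when $n$ is small. We also do not know the correct rate in Theorem \ref{thm:all}. Remark \ref{rmk:joints} explains why the present construction cannot reach the rate of Theorem \ref{thm:normal}. It would be interesting to know whether Theorem \ref{thm:smooth} holds with $\MT_\Sigma$ in place of $\MT_\Sigma^\perp$.

\subsection{Notation}

The letter $C$ denotes an \emph{absolute} constant, which may change from line to line. Constants implicit in $\lesssim$, $\gtrsim$ and $O(\cdot)$ may depend on the dimension and on $\Sigma$, but never on $R$ or on the number field. We always assume that $n$ is larger than an absolute constant and that $R$ is large in terms of $n$; the notation $o(1)$ refers to $R\to\infty$. A weight is a bounded nonnegative Borel function. Note that $\MT_\Sigma(R)$ and $\MT^\perp_\Sigma(R)$ are nondecreasing in $R>0$.

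On each Euclidean space that occurs, $\varphi$ is a fixed Schwartz function with $\supp\hat\varphi\subseteq B_{1/10}$ and $|\varphi|\ge1$ on a ball about the origin, whose radius is a sufficiently large constant depending only on $n$.

\section{A reduction and an outline}\label{sec:reduction}

\subsection{Reduction to configurations}

To the sphere and the paraboloid in $\R^N$ we associate the functions
\[
Q_{\Sph}(\zeta)=|\zeta|,\qquad Q_{\Par}(\xi,\tau)=|\xi|^2+2\tau\quad(\xi\in\R^{N-1},\ \tau\in\R).
\]
The following standard lemma lets us use many level sets of $Q_\Sigma$ at once.

\begin{lemma}\label{lemma:slice}
Let $\Sigma$ be the sphere or the paraboloid, and let $I\subseteq\R$ be measurable. Let $F$ be a Schwartz function with $\supp\hat F\subseteq Q_\Sigma^{-1}(I)$. Assume that $\supp\hat F\subseteq B_2$ for the sphere, and $\supp\hat F\subseteq B_1$ for the paraboloid. Then every weight $w$ supported in $B_R$ satisfies
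\[
\int|F|^2w\lesssim|I|\;\MT_\Sigma(2R)\,\sup_\ell Xw(\ell)\,\norm F_2^2 .
\]
The same holds with $\MT_\Sigma^\perp$, where now $\ell$ runs over lines parallel to $\nabla Q_\Sigma(\zeta)$ for some $\zeta\in\supp\hat F$.
\end{lemma}
\begin{proof}
Write $\Sigma_h=\{Q_\Sigma=h\}$. By the coarea formula, $F=\int_I\Ec_{\Sigma_h}f_h\,dh$ with $f_h=\hat F/|\nabla Q_\Sigma|$, and $\int_I\norm{f_h}_{L^2(\Sigma_h)}^2dh\lesssim\norm F_2^2$. For the paraboloid, $f_h$ is supported on a translate of $\Sigma$. For the sphere, rescaling gives $\MT_{h\Sph}(R)=\MT_{\Sph}(hR)\le\MT_{\Sph}(2R)$ for $0<h\le2$, and likewise for $\MT^\perp$. Now apply Cauchy--Schwarz in $h$, and then \eqref{eq:MT} to each $f_h$.
\end{proof}

\begin{defn}\label{def:config}
An \textit{$\epsilon$-configuration} for $Q\in\{Q_\Sph,Q_\Par\}$ consists, for every large $R$, of a nonzero Schwartz function $F$ and a finite union of unit balls $\Omega\subseteq B_{O(R)}$ such that:
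\begin{enumerate}[label=(\roman*)]
\item $\supp\hat F\subseteq B_{1/10}\cap Q^{-1}(I)$, where $I$ is a union of $O(R^\epsilon)$ intervals of length $1/R$;
\item $\int_\Omega|F|^2\gtrsim\norm F_2^2$;
\item every line meets $O(R^\epsilon)$ of the balls.
\end{enumerate}
A line is \textit{timelike} if it is parallel to $(\xi,1)$ for some $|\xi|\le1$. In a \textit{timelike $\epsilon$-configuration} for $Q_\Par$, property (iii) is required only for timelike lines.
\end{defn}

\begin{prop}\label{prop:main}
For all large $n$, there exist:
\begin{enumerate}[label=(\alph*)]
\item an $\epsilon$-configuration for $Q_\Sph$ on $\R^n$, with $\epsilon=Cn^{-1/5}\log^3n$;
\item an $\epsilon$-configuration for $Q_\Par$ on $\R^{n+1}$, with $\epsilon=Cn^{-1/5}\log^3n$;
\item a timelike $\epsilon$-configuration for $Q_\Par$ on $\R^{n+1}$, with $\epsilon=Cn^{-1}\log^2n$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:all}, and of Theorem \ref{thm:normal} for the paraboloid]
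Apply Lemma \ref{lemma:slice} with $w=\ind_\Omega$. In cases (a) and (b) it gives $1\lesssim R^{\epsilon-1}\,\MT_\Sigma(O(R))\,R^\epsilon$, and so $\MT_\Sigma(R)\gtrsim R^{1-2\epsilon}$ for all large $R$. In case (c) the vector $\nabla Q_\Par=2(\xi,1)$ is timelike on $\supp\hat F$, so the same bound holds for $\MT_\Sigma^\perp$.
\end{proof}

We prove Proposition \ref{prop:main} in Section \ref{sec:main}, and deduce the remaining results in Section \ref{sec:transfer}.

\subsection{An outline of the proof of Proposition \ref{prop:main}(a)}

Place identical unit bumps at the points of $H\Z^n$, with $H=R^{\epsilon/2}$. The frequencies of the resulting function lie on about $H^2$ spheres, because squared lengths in $\Z^n$ are integers. This familiar example (see e.g.\ \cite{LR}) has properties (i) and (ii), but some lines meet $R/H$ bumps. We want to randomize it without increasing the number of spheres.

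Let $p$ be a prime, and let $u\in\Z^n$ satisfy $u\cdot u\equiv0\bmod p^2$. Put the mass $e(u\cdot b/p)$ at each point $b$ of a coset $y/p+\Z^n+\Z u/p$. The frequencies of this measure again have integer squared length. Its support corresponds to a line $y+\F_pu$ in $\F_p^n$. Now take a family of such lines, with many well-distributed directions through each point of their union, and superpose the measures with Gaussian coefficients. The resulting masses are nearly uncorrelated complex Gaussians. About $73\%$ of their $\ell^2$ mass then lies on $37\%$ of the points.

If we do this at $\gtrsim\log R$ primes simultaneously, the mass concentrates on a polynomially sparse set, which is random enough to have few points on every line. There are now more bumps per period, so the period must be enlarged to keep them apart. This cost is shared among $n$ coordinates, and it is small when $n$ is large and the primes are small compared with $n$. Since $R\to\infty$ with $n$ fixed, there are not enough small primes in $\Q$. We find them in a number field whose degree is proportional to $\log R$.

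\section{Geometry of number fields}\label{sec:fields}

Let $K$ be a totally real field of degree $d$, with embeddings $\sigma_1,\dots,\sigma_d$, ring of integers $\Oc$, different $\Df$, and discriminant $\Delta=\Nm\Df$. Recall that $\Df^{-1}$ is the dual of $\Oc$ under the trace form, that only ramified primes divide $\Df$, and that a nonzero element of a fractional ideal $\mathfrak a$ has norm at least $\Nm\mathfrak a$ in absolute value. For a prime ideal $v$ we write $\F_v=\Oc/v$ and $q_v=|\F_v|$.

The fields we use come from a known construction, which is recalled in Appendix \ref{app:tower}.

\begin{lemma}\label{lemma:tower}
For every large integer $g$ there is an odd squarefree integer $P\le g^{3g^2}$ with the following property. For each power of two $d$, there is a totally real field $K$ of degree $d$, unramified at the primes dividing $P$, with $\log\Delta\le Cdg\log g$, such that the set $V$ of prime ideals dividing $P$ satisfies
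\[
g^2d/20\le|V|\le g^2d,\qquad g^2\le q_v\le g^4\log^2g\quad(v\in V).
\]
\end{lemma}

We need only upper bounds for lattice point counts.

\begin{lemma}\label{lemma:count}
\begin{enumerate}[label=(\arabic*)]
\item If the box $\{x:|\sigma_ix|\le\rho_i\text{ for all }i\}$ contains a nonzero element of a fractional ideal $\mathfrak a$, then it contains at most $3^d\rho_1\cdots\rho_d/\Nm\mathfrak a$ elements of $\mathfrak a$.
\item For $B\ge1$, at most $(CB)^d\Delta^2$ elements $\nu\in\Df^{-2}$ satisfy $\sum_i|\sigma_i\nu|\le Bd$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The hypothesis implies $\theta=(\rho_1\cdots\rho_d/\Nm\mathfrak a)^{1/d}\ge1$. Cut each side of the box into $\lfloor2\theta\rfloor+1\le3\theta$ equal parts. The difference of two elements of $\mathfrak a$ in one cell has norm smaller than $\Nm\mathfrak a$, so it vanishes.

(2) The open cubes of side $\Delta^{-2/d}\le1$ centered at the points $(\sigma_i\nu)_i$ are disjoint. They lie in the $\ell^1$ ball of radius $2Bd$, whose volume is $(4Bd)^d/d!\le(4eB)^d$.
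\end{proof}

\section{Webs of lines over finite fields}\label{sec:webs}

Let $W$ be a finite-dimensional vector space over $\F_q$. Given a nonempty set $\Lc$ of parametrized lines $\ell(t)=y_\ell+tu_\ell$ in $W$, with $u_\ell\ne0$, put
\[
\widetilde Y=\{(\ell(t),t):\ell\in\Lc,\ t\in\F_q\},\qquad Y=\{\ell(t):\ell\in\Lc,\ t\in\F_q\}.
\]

\begin{defn}\label{def:web}
We call $\Lc$ a \textit{web} if there is $J\ge n^5$ such that, for each $(y,t)\in\widetilde Y$, exactly $J$ members of $\Lc$ satisfy $\ell(t)=y$, and
\begin{equation}\label{eq:bias}
\Bigl|\sum_{\ell(t)=y}\chi(u_\ell)\Bigr|\le n^{-5}J\qquad\text{for every nontrivial additive character $\chi$ of $W$.}
\end{equation}
A web is \textit{static} if the projection $\widetilde Y\to Y$ is injective.
\end{defn}

Static webs will be needed for the sphere, where there is no time variable.

\begin{lemma}\label{lemma:web}
\begin{enumerate}[label=(\arabic*)]
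\item If $q>n^5$, there is a web in $\F_q$ with $|Y|=q$.
\item If $q\le n^{4/5}$ and $m=\lfloor n/3\rfloor$, there is a static web in $\F_q^m$ with $|Y|\le n^{12q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take all nonconstant affine maps. Then $J=q-1$, and the sum in \eqref{eq:bias} is $-1$.

(2) Put $J=n^{12}$. Choose independent uniform vectors $u_{s,j}\in\F_q^m$, for $s\in\F_q$ and $1\le j\le J$. For each function $z\colon\F_q\to\{1,\dots,J\}$, define
\[
\ell_z(t)=\sum_{s\in\F_q}(t-s)\,u_{s,z(s)} .
\]
The point $\ell_z(t)$ does not depend on $z(t)$. We claim that with positive probability:
\begin{enumerate}[label=(\Alph*)]
\item every direction $\sum_su_{s,z(s)}$ is nonzero;
\item $\ell_z(t)=\ell_{z'}(t')$ only if $t=t'$ and $z=z'$ on $\F_q\setminus\{t\}$;
\item $|\sum_j\chi(u_{s,j})|\le n^{-5}J$ for all $s$ and all nontrivial $\chi$.
\end{enumerate}
Consider $\ell_z(t)-\ell_{z'}(t')$ as a linear combination of the $u_{s,j}$. If $t\ne t'$, the coefficient of $u_{t',z(t')}$ is $t-t'\neq0$. If $t=t'$ and $z(s)\ne z'(s)$ for some $s\ne t$, the coefficient of $u_{s,z(s)}$ is $t-s\ne0$. In both cases the difference is uniformly distributed, as is each direction in (A). So (A) or (B) fails with probability at most $2q^2J^{2q}q^{-m}$. By Hoeffding's inequality for the real and imaginary parts, (C) fails with probability at most $4q^{m+1}e^{-n^2/8}$. Both bounds tend to $0$ as $n\to\infty$, which proves the claim.

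By (B), the maps $\ell_z$ are distinct and $\widetilde Y\to Y$ is injective. Also by (B), the lines through $(\ell_z(t),t)$ are exactly the $J$ lines obtained by varying $z(t)$. Their directions form a translate of $(u_{t,j})_j$, so (C) gives \eqref{eq:bias}. Finally $|Y|=qJ^{q-1}\le n^{12q}$.
\end{proof}

\begin{rmk}\label{rmk:joints}
By \eqref{eq:bias}, the directions at each point of a web span $W$, so every point of $Y$ is a joint. The polynomial argument for the joints theorem \cite{KSS,Qui} then shows that no nonzero polynomial of degree less than $q$ vanishes on $Y$. Hence $|Y|\ge\binom{m+q-1}{m}$, and Lemma \ref{lemma:web}(2) is sharp apart from the constant $12$. This exponential growth in $q$ forces us to use primes much smaller than $n$ in cases (a) and (b), and it is the source of the weaker rate in Theorem \ref{thm:all}.
\end{rmk}

\section{Gaussian estimates}\label{sec:gauss}

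This section provides the random coefficients. In the application, $\Ac$ will index the bumps, and each $T\in\Tc$ will be a set of bumps near a line.

\begin{prop}\label{prop:sieve}
Let $\Ac$ and $V$ be finite nonempty sets, with $|V|\ge10^5\log n\log R$. For each $v\in V$, suppose we are given an equivalence relation $\sim_v$ on $\Ac$, and unit vectors $\phi_v(b)$, $b\in\Ac$, in a finite-dimensional complex Hilbert space $\Hc_v$, such that
\begin{equation}\label{eq:orth}
|\langle\phi_v(b),\phi_v(b')\rangle|\le n^{-5}\qquad\text{unless }b\sim_vb'.
\end{equation}
Let $\Tc$ be a family of at most $R^{n^2}$ subsets of $\Ac$, each of size at most $R^2$. Suppose that any two distinct elements $b,b'$ of one $T\in\Tc$ satisfy $b\sim_vb'$ for fewer than $25\log R/\log n$ indices $v$.

Then there are $\Psi\in\bigotimes_v\Hc_v$ and $\Gc\subseteq\Ac$ such that, with $c(b)=\langle\bigotimes_v\phi_v(b),\Psi\rangle$,
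\[
\sum_{b\in\Gc}|c(b)|^2>\frac12\sum_{b\in\Ac}|c(b)|^2\qquad\text{and}\qquad|T\cap\Gc|\le R^{1/n}\quad\text{for all }T\in\Tc .
\]
\end{prop}

The hypothesis on pairs is the one used in Gallagher's larger sieve \cite{Gal}. We exploit it in about $\log n$ stages, each of which takes the square root of our bound for the number of surviving points of $T$. All Gaussian vectors below are centered and circularly symmetric.

\begin{lemma}\label{lemma:gauss}
Let $Z$ be a complex Gaussian vector with at most $L$ coordinates, whose covariance matrix is within $1/100$ of the identity in operator norm. The probability that at least $0.59L$ coordinates have modulus at least $1$ is at most $e^{-L/20}$.
\end{lemma}
\begin{proof}
The density of $Z$ is at most $(101/99)^L\le e^{0.03L}$ times the density of a vector of independent Gaussians of variance $1.01$. Each of these has modulus at least $1$ with probability $e^{-1/1.01}<0.39$. For the independent vector, Hoeffding's inequality bounds the probability in question by $e^{-0.08L}$.
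\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
\textit{The random construction.} For $0\le j\le j_0=\lceil\log_2n\rceil$, set
\[
\beta_j=2^{-j},\qquad M_j=\lceil60\beta_j\log R\rceil\le61\beta_j\log R .
\]
Partition $V$ into \textit{blocks} of levels $0,\dots,j_0$, so that there are $M_j$ blocks of level $j$, each of size at least $250/\beta_j$. This is possible because $61\cdot250\,(j_0+1)\log R\le|V|$.

Independently for each block $B$, choose a standard Gaussian vector $\Psi_B\in\bigotimes_{v\in B}\Hc_v$, and let $\Psi=\bigotimes_B\Psi_B$. Then
\[
c(b)=\prod_BZ_B(b),\qquad Z_B(b)=\Bigl\langle\bigotimes_{v\in B}\phi_v(b),\Psi_B\Bigr\rangle,
\]
and each $Z_B(b)$ is a complex Gaussian of variance $1$. Write $b\sim_Bb'$ if $b\sim_vb'$ for all $v\in B$. By \eqref{eq:orth}, the covariance of $Z_B(b)$ and $Z_B(b')$ has modulus at most $n^{-5}$ unless $b\sim_Bb'$.

Let $\Gc_j$ be the set of $b$ such that $|Z_B(b)|\ge1$ for at least $0.6M_j$ blocks of level $j$. Put $\Gc=\bigcap_j\Gc_j$ and $T_j=T\cap\Gc_0\cap\dots\cap\Gc_j$, with $T_{-1}=T$. Say that level $j$ \textit{succeeds} if $|T_j|\le R^{\beta_j}$ for all $T\in\Tc$. If all levels succeed, then $|T\cap\Gc|\le R^{1/n}$ for all $T$.

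\smallskip
\textit{Large sets contain spread tuples.} Fix $j$, write $\beta=\beta_j$ and $M=M_j$, and consider only blocks of level $j$. Put
\[
k=n^4,\qquad r=\Bigl\lceil\frac{\beta\log R}{10\log n}\Bigr\rceil\le\frac{\beta\log R}{5\log n}\le\frac M{100}.
\]
By hypothesis, two distinct elements of $T$ are equivalent on fewer than $r$ blocks. In a tuple $(b^1,\dots,b^k)$, call $b^i$ \textit{fresh} on $B$ if $b^i\not\sim_Bb^{i'}$ for all $i'<i$. Call the tuple \textit{spread} if each $b^i$ fails to be fresh on fewer than $r$ blocks. This notion does not depend on $\Psi$.

Every subset of $T$ with more than $R^\beta$ elements contains a spread tuple. Indeed, suppose that $b^1,\dots,b^{i-1}$ have been chosen. An element of $T$ which cannot serve as $b^i$ is equivalent, on each of some $r$ blocks, to one of the earlier points. These blocks and earlier points determine the element uniquely. Since $M/r\le610\log n\le n/e$, the number of such elements is at most
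\[
\binom Mrk^r\le\Bigl(\frac{eMk}r\Bigr)^r\le n^{5r}\le R^\beta .
\]
So the tuple can be chosen greedily.

\smallskip
\textit{Spread tuples do not survive.} Fix a spread tuple, and consider the variables $Z_B(b^i)$ with $b^i$ fresh on $B$. There are at most $kM$ of them. Different blocks are independent, and the points which are fresh on $B$ are pairwise inequivalent on $B$. Thus the covariance matrix is within $kn^{-5}\le1/100$ of the identity. If every $b^i$ lies in $\Gc_j$, then at least $k(0.6M-r)\ge0.59kM$ of these variables have modulus at least $1$. By Lemma \ref{lemma:gauss}, this has probability at most $e^{-kM/20}\le R^{-3\beta k}$.

Condition on the Gaussians of levels less than $j$, and suppose that those levels have succeeded. Then $|T_{j-1}|\le R^{2\beta}$ for all $T$; for $j=0$ this is a hypothesis. A union bound over $T$ and over the spread tuples in $T_{j-1}$ shows that level $j$ fails with probability at most
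\[
R^{n^2}R^{2\beta k}R^{-3\beta k}\le R^{n^2-n^3/2}\le R^{-n},
\]
where we used $\beta\ge1/(2n)$. Hence the event $\mathcal F$ that some level fails has probability $O(R^{-n})$.

\smallskip
\textit{Most of the mass survives.} Let $S=|\Ac|^{-1}\sum_{\Ac}|c|^2$ and $S'=|\Ac|^{-1}\sum_{\Gc}|c|^2$. Then $\E S=1$. Since $\E|Z_B(b)|^4=2$, we also have $\E S^2\le2^{\sum_jM_j}\le R^{100}$. By Cauchy--Schwarz, $\E[S\ind_{\mathcal F}]=o(1)$.

For fixed $b$, weight the probability measure by the density $|c(b)|^2=\prod_B|Z_B(b)|^2$. The events $|Z_B(b)|\ge1$ remain independent, and each now has probability $\int_1^\infty xe^{-x}dx=2/e>0.73$. As $M_j\to\infty$, the law of large numbers gives $\E[|c(b)|^2\ind_{b\in\Gc}]=1-o(1)$, uniformly in $b$. Therefore
\[
\E\bigl[(S'-S/2)\ind_{\mathcal F^c}\bigr]\ge\E S'-\E[S\ind_{\mathcal F}]-\tfrac12=\tfrac12-o(1)>0 .
\]
So there is an outcome outside $\mathcal F$ with $S'>S/2$.
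\end{proof}

\section{Nearly maximal loss for local Mizohata--Takeuchi}\label{sec:main}

We prove the three cases of Proposition \ref{prop:main} together. Let $N=n$ in case (a) and $N=n+1$ otherwise, and set
\[
\begin{array}{llll}
\text{in cases (a), (b):}&g=\lfloor n^{1/5}/\log n\rfloor,&m=\lfloor n/3\rfloor,&\Gamma=\exp(n^{4/5});\\[2pt]
\text{in case (c):}&g=n^3,&m=1,&\Gamma=n^{53}.
\end{array}
\]
Put $\delta=\frac1{12}\Gamma^{-g^2/n}$. These parameters depend only on $n$. Given $R$, let $d$ be the least power of two with $g^2d\ge2\cdot10^6\log n\log R$, and take $P,K,V$ from Lemma \ref{lemma:tower}. Then
\begin{equation}\label{eq:params}
|V|\ge10^5\log n\log R,\qquad g^2d\le C\log n\log R,\qquad(3\delta)^{nd}\,\Gamma^{|V|}\le\tfrac14 .
\end{equation}
We have $n^{1/3}\le q_v\le n^{4/5}/\log^2n$ in cases (a) and (b), and $n^6\le q_v\le n^{13}$ in case (c). So Lemma \ref{lemma:web} provides, for each $v\in V$, a web $\Lc_v$ in $\F_v^m$. It is static in cases (a) and (b). We denote its data by $Y_v,\widetilde Y_v,J_v$. In all cases
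\begin{equation}\label{eq:Gamma}
3+q_v^2|Y_v|^2\le\Gamma .
\end{equation}

\subsection{Construction of the point set}

We use two standard facts about the form $x\cdot x$ on $\F_v^n$, where $q_v$ is odd. First, it has a totally isotropic subspace of dimension $m$, since $m\le n/2-1$. Second, by Witt's theorem, the orbits of the orthogonal group on nonzero vectors are the sets $\{x\ne0:x\cdot x=h\}$. Each has at least $q_v^{n-1}-q_v^{n/2}-1\ge q_v^{n-2}$ elements.

Embed $\F_v^m$ in $\F_v^n$ as a totally isotropic subspace, and apply a uniformly random orthogonal transformation, independently for each $v$. Call the image $W_v$, and regard $\Lc_v$ as a web in $W_v$. For a fixed nonzero $x\in\F_v^n$, the orbit bound gives
\begin{equation}\label{eq:random}
\Pr(x\in Y_v-Y_v)\le q_v^{2-n}|Y_v|^2,\qquad\Pr(x\in W_v^\perp)\le q_v^{2-m}.
\end{equation}

Define $\Bc\subseteq K^N$ by
\begin{align*}
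\Bc&=\{a/P:a\in\Oc^n,\ a\bmod v\in Y_v\text{ for all }v\in V\}&&\text{in case (a)},\\
\Bc&=\{(a/P,t):(a,t)\in\Oc^{n}\times\Oc,\ (a,t)\bmod v\in\widetilde Y_v\text{ for all }v\in V\}&&\text{in cases (b), (c)}.
\end{align*}
Each $b\in\Bc$ determines a point $(y_v,t_v)\in\widetilde Y_v$, with $y_v=a\bmod v$. In case (a) this uses the fact that the web is static. For $b,b'\in\Bc$, write $b\sim_vb'$ if $t_v=t_v'$ and the vector $(a-a')/P$ is $v$-integral, with reduction in $W_v^\perp$. This is an equivalence relation, and it descends to the finite nonempty set $\Ac=\Bc/P\Oc^N$.

\begin{lemma}\label{lemma:sep}
The orthogonal transformations can be chosen so that the following hold for all distinct $b,b'\in\Bc$.
\begin{enumerate}[label=(\arabic*)]
\item We have $|\sigma_i(b-b')|_\infty>\delta$ for some $i$.
\item Suppose that $|\sigma_1(b-b')|_\infty\le R^2\delta$, and $|\sigma_i(b-b')|_\infty\le\delta$ for $i\ge2$. In case (c), suppose also that $t\ne t'$. Then $b\sim_vb'$ for at most $24\log R/\log n$ primes $v\in V$.
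\end{enumerate}
\end{lemma}
\begin{proof}
Since $q_v\ge n^{1/3}$, it suffices in (2) to prove $\prod_{v:\,b\sim_vb'}q_v\le R^8$.

Suppose first that we are in case (b) or (c), and that $t\ne t'$. Some conjugate of $t-t'$ has modulus at least $1>\delta$, which gives (1). The product in (2) is at most $|\Nm(t-t')|\le R^2$.

For all other pairs, $\gamma=(a-a')/P$ is nonzero and \textit{admissible}, meaning that $P\gamma\bmod v\in Y_v-Y_v$ for every $v\in V$. For any nonzero $\gamma\in P^{-1}\Oc^n$, let $\pi(\gamma)$ be the product of $q_v$ over those $v\in V$ at which $\gamma$ is integral with reduction in $W_v^\perp$. Put $\mu=\max(m-2,0)$. For $\rho\ge1$, let $\Xi_\rho$ be the sum of $\pi(\gamma)^\mu$ over all admissible $\gamma\ne0$ in the box
\[
|\sigma_1\gamma|_\infty\le\rho\delta,\qquad|\sigma_i\gamma|_\infty\le\delta\quad(i\ge2).
\]

We estimate $\E\,\Xi_\rho$. Given $\gamma$, let $\mathfrak d$ be the product of the $v\in V$ at which $\gamma$ is not integral. Let $\mathfrak e$ be the product of the $v\in V$ at which it is integral with reduction zero. Then $\gamma\in(\mathfrak e\mathfrak d^{-1})^n$. By Lemma \ref{lemma:count}(1), the box contains at most
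\[
\bigl(\rho(3\delta)^d\Nm\mathfrak d/\Nm\mathfrak e\bigr)^n
\]
nonzero vectors with given $\mathfrak d$ and $\mathfrak e$. The expectation of $\ind_{\gamma\text{ admissible}}\,\pi(\gamma)^\mu$ is a product over $v$. By \eqref{eq:random}, the factor is at most $q_v^{2-n}|Y_v|^2$ if $v\mid\mathfrak d$, it equals $q_v^\mu$ if $v\mid\mathfrak e$, and it is at most $2$ otherwise. Summing over $\mathfrak d,\mathfrak e$ and using \eqref{eq:Gamma} and \eqref{eq:params}, we get
\[
\E\,\Xi_\rho\le\rho^n(3\delta)^{nd}\prod_{v\in V}\bigl(q_v^2|Y_v|^2+q_v^{\mu-n}+2\bigr)\le\rho^n/4 .
\]
With probability at least $1/2$, therefore, $\Xi_1<1$ and $\Xi_{R^2}<R^{2n}$. The first inequality says that the sum $\Xi_1$ is empty, which proves (1). In cases (a) and (b) we have $\mu\ge n/4$, so the second inequality gives $\pi(\gamma)\le R^8$, which proves (2).
\end{proof}

We fix such a choice from now on.

\subsection{Construction of the local vectors}

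Since $P$ is squarefree and unramified, $\Oc/P^2\Oc=\prod_{v\in V}\Oc/v^2$. Accordingly, the character $z\mapsto e(\Tr(z)/P^2)$ factors as $\prod_v\chi_v$. The character $x\mapsto\chi_v(Px)$ of $\F_v$ is nontrivial. Otherwise $\Tr(v^{-1})\subseteq\Z$, and $v$ would divide $\Df$.

The direction $u_\ell$ of a line $\ell\in\Lc_v$ is nonzero and isotropic. By Hensel's lemma it has a lift $\tilde u_\ell\in(\Oc/v^2)^n$ with $\tilde u_\ell\cdot\tilde u_\ell=0$. For $b\in\Bc$, define a unit vector $\phi_v(b)$ in $\Hc_v=\mathbb C^{\Lc_v}$ by
\[
\phi_v(b)(\ell)=J_v^{-1/2}\,\ind_{\ell(t_v)=y_v}\,\chi_v(\tilde u_\ell\cdot a).
\]
It depends only on the class of $b$ in $\Ac$.

\begin{lemma}\label{lemma:orth}
These vectors satisfy \eqref{eq:orth}.
\end{lemma}
\begin{proof}
Suppose $b\not\sim_vb'$. If $(y_v,t_v)\ne(y_v',t_v')$, then at most one $\ell$ contributes to the inner product, which is thus at most $1/J_v\le n^{-5}$ in modulus. Otherwise $(a-a')/P$ is $v$-integral, and its reduction $x$ lies outside $W_v^\perp$. The inner product is then
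\[
J_v^{-1}\sum_{\ell(t_v)=y_v}\chi_v(P\,u_\ell\cdot x).
\]
Since $u\mapsto\chi_v(P\,u\cdot x)$ is a nontrivial character of $W_v$, we may apply \eqref{eq:bias}.
\end{proof}

Embed $K^N$ in $(\R^N)^d$ by $(\sigma_1,\dots,\sigma_d)$, and let $\T=(\R^N)^d/P\Oc^N$. The characters of $\T$ are $x\mapsto e(\langle\zeta,x\rangle)$, where $\zeta\in(P^{-1}\Df^{-1})^N$ and $\langle\zeta,x\rangle=\sum_i\sigma_i\zeta\cdot x_i$. In cases (b) and (c) write $\zeta=(\xi,\tau)$. In case (a) write $\zeta=\xi$ and put $\tau=0$. Define
\[
\nu(\zeta)=\xi\cdot\xi+2\tau\in K .
\]
The next lemma shows that, whatever the coefficients, the denominator $P$ disappears from $\nu(\zeta)$.

\begin{lemma}\label{lemma:spectrum}
Let $c(b)=\langle\bigotimes_v\phi_v(b),\Psi\rangle$, with $\Psi$ arbitrary. If $\sum_{b\in\Ac}c(b)e(-\langle\zeta,b\rangle)\ne0$, then $\nu(\zeta)\in\Df^{-2}$.
\end{lemma}
\begin{proof}
By linearity we may assume that $c(b)=\prod_v\phi_v(b)(\ell_v)$, for one choice of lines $\ell_v\in\Lc_v$. By the Chinese remainder theorem there are $y,u\in\Oc^n$ with $y\equiv y_{\ell_v}\bmod v$ and $u\equiv\tilde u_{\ell_v}\bmod v^2$ for all $v$. In particular $u\cdot u\in P^2\Oc$.

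In cases (b) and (c), the support of $c$ in $\Bc$ is the coset $(y/P,0)+\Lambda$, where
\[
\Lambda=\{(x+tu/P,\,t):x\in\Oc^n,\ t\in\Oc\}\supseteq P\Oc^N .
\]
In case (a) the web is static, so $\ell_v(t_v)=y_v$ holds exactly when $y_v$ lies on $\ell_v$. The support is then $y/P+\Lambda$, where $\Lambda=\Oc^n+\Oc u/P$. In all cases, $c$ is a constant multiple of $e(\Tr(\frac uP\cdot\frac aP))$ on its support.

Write $\xi=u/P+\eta$. By orthogonality of characters on $\Lambda/P\Oc^N$, the sum vanishes unless
\[
\Tr\bigl(\eta\cdot x+t(\eta\cdot u/P+\tau)\bigr)\in\Z\qquad\text{for all }x\in\Oc^n,\ t\in\Oc .
\]
This means that $\eta\in(\Df^{-1})^n$ and $\eta\cdot u/P+\tau\in\Df^{-1}$. Hence
\[
\nu(\zeta)=\eta\cdot\eta+2(\eta\cdot u/P+\tau)+u\cdot u/P^2\in\Df^{-2}.\qedhere
\]
\end{proof}

\subsection{Construction of the coefficients}

Put $\lambda=\delta/n$. Let $A$ be the dilation of $\R^N$ given by $Ax=\lambda x$ in case (a), and by $A(x,t)=(\lambda x,\lambda^2t)$ otherwise. Physical space will be embedded in $(\R^N)^d$ by $\iota(x)=(Ax,0,\dots,0)$.

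Fix a $1/R$-net of cardinality $O(R^N)$ in the set of unit vectors of $\R^N$; in case (c), use the set of timelike unit vectors instead. Let $\kappa$ be a large constant depending only on $n$. For $b_0\in\Bc$ and $\omega$ in the net, the \textit{tube} $T(b_0,\omega)$ is the set of $b\in\Bc$ such that
\[
|\sigma_i(b-b_0)|_\infty\le\delta/2\quad(i\ge2),\qquad\operatorname{dist}\bigl(A^{-1}\sigma_1(b-b_0),\,[-3R,3R]\omega\bigr)\le\kappa .
\]

\begin{lemma}\label{lemma:coeff}
There are a function $c$ on $\Ac$ of the form in Lemma \ref{lemma:spectrum}, and a set $\Gc\subseteq\Ac$, such that $\sum_\Gc|c|^2>\frac12\sum_\Ac|c|^2$ and every tube contains $O(R^{1/n})$ points whose class lies in $\Gc$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:sep}(1), the points $A^{-1}\sigma_1b$, for $b$ in a tube, are $1$-separated. So a tube has $O(R)$ points. In case (c), only $O(1)$ of them share a value of $t$, because $\omega$ is timelike. In that case we split each tube into $O(1)$ parts, on each of which the values of $t$ are distinct. In the other cases we regard each tube as a single part.

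Lemma \ref{lemma:sep}(2) applies to any two distinct points of a part. In particular, they are inequivalent at some $v$, so each part injects into $\Ac$. Let $\Tc$ be the family of images of the parts, where $b_0$ runs over representatives of $\Ac$. By \eqref{eq:params},
\[
|\Ac|\le P^{2Nd}\le\exp(Cn\,g^2d\log n)\le R^{Cn\log^2n},
\]
and so $|\Tc|\le R^{n^2}$. Together with \eqref{eq:params} and Lemma \ref{lemma:orth}, this verifies the hypotheses of Proposition \ref{prop:sieve}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Fix an absolute nonzero function $\psi_0\in C_c^\infty(-\frac14,\frac14)$. Let $\psi$ be the tensor product of $Nd$ copies of $\psi_0(\cdot/\delta)$. With $c$ and $\Gc$ from Lemma \ref{lemma:coeff}, define a function and a set on $\T$ by
\[
U(x)=\sum_{b\in\Bc}c(b)\psi(x-b),\qquad\widetilde\Omega=\bigcup_{b\in\Gc}\bigl(b+[-\delta/4,\delta/4]^{Nd}\bigr).
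\]
By Lemma \ref{lemma:sep}(1), the bumps have disjoint supports. Hence $\norm U_{L^2(\widetilde\Omega)}^2>\frac12\norm U_2^2$, and $\norm{\partial U}_2\le C\delta^{-1}\norm U_2$ for each of the $Nd$ coordinate derivatives $\partial$.

Let $U'$ be the trigonometric polynomial obtained from $U$ by retaining the frequencies with
\begin{equation}\label{eq:trunc}
|\sigma_1\zeta|^2\le Cn\delta^{-2},\qquad\sum_i|\sigma_i\zeta|^2\le Cnd\,\delta^{-2}.
\end{equation}
If the absolute constant here is large enough, Plancherel's theorem and Markov's inequality give $\norm{U-U'}_2\le\frac15\norm U_2$. Thus
\begin{equation}\label{eq:mass}
\norm{U'}_{L^2(\widetilde\Omega)}\ge\tfrac12\norm{U}_2\ge\tfrac12\norm{U'}_2>0 .
\end{equation}
For $\theta\in\T$, define on $\R^N$
\[
F_\theta(x)=U'(\theta+\iota x)\,\varphi(x/R),\qquad\Omega_\theta=\{x\in B_R:\theta+\iota x\in\widetilde\Omega\}.
\]

\subsubsection{The Fourier support}

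Let $\zeta$ be a frequency of $U'$. Lemma \ref{lemma:spectrum} gives $\nu(\zeta)\in\Df^{-2}$, and \eqref{eq:trunc} gives $\sum_i|\sigma_i\nu(\zeta)|\le Cnd\,\delta^{-2}$. By Lemma \ref{lemma:count}(2), $\nu(\zeta)$ takes at most $(Cn\delta^{-2})^d\Delta^2$ values. By \eqref{eq:params}, the logarithm of this number is at most
\[
Cd\Bigl(\log n+\frac{g^2\log\Gamma}n+g\log g\Bigr)\le\epsilon\log R,\qquad\text{where }\epsilon=C\log n\,\Bigl(\frac{\log\Gamma}n+\frac{\log n}g\Bigr).
\]
Our parameters give $1/n\le\epsilon\le Cn^{-1/5}\log^3n$ in cases (a) and (b), and $1/n\le\epsilon\le Cn^{-1}\log^2n$ in case (c).

The function $\hat F_\theta$ is supported within distance $1/R$ of the points $A\sigma_1\zeta$. By \eqref{eq:trunc}, these points have length at most $Cn^{-1/2}\le1/20$. Moreover
\[
Q_\Sph(A\sigma_1\zeta)=\lambda\sqrt{\sigma_1\nu(\zeta)}\quad\text{in case (a)},\qquad Q_\Par(A\sigma_1\zeta)=\lambda^2\sigma_1\nu(\zeta)\quad\text{in cases (b), (c)}.
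\]
So the relevant function $Q$ takes at most $R^\epsilon$ values on these points. As $Q$ is Lipschitz on $B_1$, property (i) of Definition \ref{def:config} holds for every $\theta$.

\subsubsection{The concentration of mass}

By translation invariance of the measure on $\T$,
\[
\int_\T\int_{\Omega_\theta}|F_\theta|^2\,dx\,d\theta\ge|B_R|\,\norm{U'}_{L^2(\widetilde\Omega)}^2,\qquad\int_\T\norm{F_\theta}_2^2\,d\theta=R^N\norm\varphi_2^2\norm{U'}_2^2 .
\]
By \eqref{eq:mass}, there is $\theta$ for which $F=F_\theta$ is nonzero and $\int_{\Omega_\theta}|F|^2\gtrsim\norm F_2^2$. Property (ii) then holds for any $\Omega\supseteq\Omega_\theta$.

\subsubsection{The X-ray bound}

Lift $\theta$ to $(\theta_1,\dots,\theta_d)\in(\R^N)^d$. The set $\Omega_\theta$ is the intersection of $B_R$ with a union of boxes of diameter $O(1)$. Their centers are $A^{-1}(\sigma_1b-\theta_1)$, where $b\in\Bc$ has class in $\Gc$ and $|\sigma_ib-\theta_i|_\infty\le\delta/4$ for $i\ge2$. Cover each box that meets $B_R$ by $O(1)$ unit balls meeting it, and let $\Omega$ be the union of these balls.

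Consider a line, timelike in case (c), which meets a ball belonging to $b_0$. Choose $\omega$ in the net within $1/R$ of its direction. If $\kappa$ is large enough, every ball that the line meets belongs to some $b\in T(b_0,\omega)$. By Lemma \ref{lemma:coeff}, there are $O(R^{1/n})$ such balls. This proves (iii), and completes the proof of Proposition \ref{prop:main}. \qed

\section{Normal lines on other hypersurfaces}\label{sec:transfer}

\subsection{From the paraboloid to the sphere}

We replace the time variable by the position along a periodic family of long, disjoint, parallel tubes. Moving a lattice in a generic direction is a device from the study of the Schr\"odinger maximal function; see \cite{LR}.

\begin{prop}\label{prop:transfer}
Suppose there is a timelike $\epsilon$-configuration for $Q_\Par$ on $\R^{n+1}$, and let $l\in\{n,n+1\}$. Then $\MT^\perp_{\Sph^{n+l-1}}(R)\gtrsim R^{1-2\epsilon-12/l}$ for all large $R$.
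\end{prop}
\begin{proof}
Let $(F,\Omega)$ be the configuration at scale $R$, and put $H=R^{3/l}$. For a unit vector $\omega\in\R^l$, let $y^\perp$ be the component of $y\in\R^l$ orthogonal to $\omega$, and put $\norm y_*=\max(|y\cdot\omega|/R,|y^\perp|)$. We can choose $\omega$ so that
\begin{equation}\label{eq:dioph}
\norm z_*>H^{1/2}\qquad\text{for all nonzero }z\in H\Z^l .
\end{equation}
Indeed, a random $\omega$ violates this with probability
\[
\lesssim\sum_{z\in H\Z^l,\ 0<|z|\le2RH^{1/2}}\bigl(H^{1/2}/|z|\bigr)^{l-1}\lesssim RH^{-l/2}=R^{-1/2}.
\]
Let $\Theta(y)=\varphi\bigl((y\cdot\omega)\omega/R+y^\perp\bigr)$. On $\R^n\times\R^l$, define
\[
G_0(x,y)=F(x,y\cdot\omega)\Theta(y),\quad G_1(x,y)=\sum_{z\in H\Z^l}G_0(x,y-z),\quad G=e(\omega\cdot y)\varphi(y/R)\,G_1 .
\]
Let $\Omega_0=\{(x,y):(x,y\cdot\omega)\in\Omega,\ |y^\perp|\le1\}$. By \eqref{eq:dioph}, its translates by $\{0\}\times H\Z^l$ are disjoint. Let $w$ be the indicator function of the part of their union where $|y|\le R$.

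\smallskip
\textit{Fourier support.} Every point of $\supp\hat G$ has the form $(\xi,\omega+\eta+\rho)$, where $|\rho|\le1/R$, $\eta\in H^{-1}\Z^l$, $|\eta|\le1/4$, and $(\xi,\eta\cdot\omega)$ is within $1/R$ of $\supp\hat F$. Its length lies in $(1/2,2)$, and its squared length is
\[
1+Q_\Par(\xi,\eta\cdot\omega)+|\eta|^2+O(1/R).
\]
Since $|\eta|^2$ takes $O(H^2)$ values, the lengths lie in a set of measure $O(H^2R^{\epsilon-1})$.

\smallskip
\textit{Mass.} By \eqref{eq:dioph} and the rapid decay of $\varphi$, we have $\sum_z|\Theta(y-z)|\lesssim1$ everywhere, and $\sum_{z\ne0}|\Theta(y-z)|=o(1)$ on $\Omega_0$. Also
\[
\iint|F(x,y\cdot\omega)|^2|\Theta(y)|\,dx\,dy\lesssim\norm F_2^2 .
\]
Applying Cauchy--Schwarz in $z$ and unfolding, we obtain
\[
\int_{\R^n\times[0,H]^l}|G_1|^2\lesssim\norm F_2^2,\qquad\int_{\Omega_0}|G_1-G_0|^2=o(1)\norm F_2^2 .
\]
Property (ii) gives $\int_{\Omega_0}|G_0|^2\gtrsim\norm F_2^2$, and so the same holds for $G_1$. Since $G_1$ is periodic and $H=o(R)$, it follows that
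\[
\int|G|^2w\gtrsim(R/H)^l\norm F_2^2\gtrsim\norm G_2^2 .
\]

\smallskip
\textit{Normal lines.} Consider a line $s\mapsto(x_0+s\xi,\ y_0+s(\omega+\eta+\rho))$ whose direction is a point of $\supp\hat G$. We may assume that $w(x_0,y_0)=1$. If $w=1$ at the parameter $s$, then $|s|\lesssim R$, and there is $t=O(R)$ with
\[
(x_0+s\xi,t)\in\Omega,\qquad y_0+s\eta+(s-t)\omega\in H\Z^l+O(1).
\]
Divide the parameters $s$ into $O(H^2)$ classes, according to the unit interval containing $s$ modulo $H^2$. If $s,s'$ lie in one class, then $(s-s')\eta\in H\Z^l+O(1)$. Hence $\bigl((s-t)-(s'-t')\bigr)\omega$ lies within $O(1)$ of some $z\in H\Z^l$. This $z$ has $\norm z_*\lesssim1$, so it vanishes by \eqref{eq:dioph}.

On each class we therefore have $t=s+s_0+O(1)$ for a fixed $s_0$, and the point $(x_0+s\xi,s+s_0)$ lies within $O(1)$ of $\Omega$. This point moves along a timelike line. Applying (iii) to $O(1)$ parallel lines, we see that only $O(R^\epsilon)$ balls of $\Omega$ come within $O(1)$ of it. Summing over the classes, the integral of $w$ along our line is $O(H^2R^\epsilon)$.

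Lemma \ref{lemma:slice} now gives $1\lesssim H^4R^{2\epsilon-1}\,\MT^\perp_{\Sph^{n+l-1}}(O(R))$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
The paraboloid was treated in Section \ref{sec:reduction}. For the sphere, combine Propositions \ref{prop:main}(c) and \ref{prop:transfer}, noting that every large dimension has the form $n+l$. The lower bound for $1-\alpha^\perp$ is \eqref{eq:CIW}.
\end{proof}

\subsection{From the sphere to smooth hypersurfaces}

We find nearly spherical sections of $\Sigma$ by means of the following Dvoretzky-type theorem. It is due to Dol'nikov--Karasev in even degree and to Birch in odd degree.

\begin{thm}[{\cite[Theorems 1 and 4]{DK}}]\label{thm:DK}
Given $j$ and $k$, every real homogeneous polynomial of degree $j$ on a Euclidean space of sufficiently large dimension restricts, on some $k$-dimensional subspace, to a multiple of $|\xi|^j$ if $j$ is even, and to zero if $j$ is odd.
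\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Assume $\epsilon<1$. By Theorem \ref{thm:all}, we can fix $k$ with $\MT_{\Sph^{k-1}}(R)\gtrsim R^{1-\epsilon/2}$. Fix also an integer $D\ge4/\epsilon$.

An affine change of variables alters $\MT^\perp_\Sigma$ and its argument by bounded factors. So we may assume that $\Sigma$ contains the graph of a smooth function $\Phi$ defined near $0\in\R^{n-1}$, with $\nabla\Phi(0)=0$, and with $\Phi(\xi)=|\xi|^2+O(|\xi|^3)$ on a subspace of dimension at least $(n-1)/2$. Starting from this subspace, apply Theorem \ref{thm:DK} successively to the Taylor terms of degrees $3,\dots,D$. If $n$ is large in terms of $k$ and $D$, we obtain a $k$-dimensional subspace $E$ and a polynomial $h$ such that
\[
\Phi(\xi)=h(|\xi|^2)+O(|\xi|^{D+1})\qquad(\xi\in E).
\]

Put $\rho=R^{-1/D}$, and let $S$ be the sphere of radius $\rho$ in $E$. Since $\MT_S(R)=\MT_{\Sph^{k-1}}(\rho R)$, there are $f\in L^2(S)$ and a weight $w_0$ on $E\cap B_R$ with
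\[
\norm f_2=1,\qquad\sup Xw_0=1,\qquad\int_E|\Ec_Sf|^2w_0\gtrsim(\rho R)^{1-\epsilon/2}.
\]
Write points of $\R^n$ as $(x,y)\in E\times E^\perp$, and let $y_n$ be the vertical coordinate. Define
\[
F(x,y)=\Ec_Sf(x)\,e(h(\rho^2)y_n)\,\varphi((x,y)/R),\qquad w(x,y)=w_0(x)\ind_{|y|\le R}.
\]
Then $\int|F|^2w\gtrsim R^{n-k}(\rho R)^{1-\epsilon/2}$. The trace inequality gives $\int_B|\Ec_Sf|^2\lesssim R$ for every ball $B\subseteq E$ of radius $R$, uniformly in $\rho$ by scaling. Hence $\norm F_2^2\lesssim R^{n-k+1}$.

Let $\Sigma'$ be the part of the graph of $\Phi$ above the $1/R$-neighborhood of $S$. Since $\rho^{D+1}\le1/R$, the support of $\hat F$ is covered by vertical translates of $\Sigma'$ through distances $O(1/R)$. At points within $1/R$ of $\xi\in S$, the $E$-component of $\nabla\Phi$ is $2\xi+O(\rho^2)$. So every unit normal of $\Sigma'$ has $E$-component of length $\gtrsim\rho$, and $Xw\lesssim\rho^{-1}$ on lines in these directions. Slicing into vertical translates as in Lemma \ref{lemma:slice}, we obtain
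\[
R^{n-k}(\rho R)^{1-\epsilon/2}\lesssim R^{-1}\,\MT^\perp_\Sigma(2R)\,\rho^{-1}R^{n-k+1}.
\]
Therefore $\MT^\perp_\Sigma(2R)\gtrsim R^{1-\epsilon/2-2/D}\ge R^{1-\epsilon}$.
\end{proof}

\appendix

\section{The tower of fields}\label{app:tower}

We use the method of Hajir--Maire--Ramakrishna \cite{HMR} for cutting towers by powers of Frobenius elements. Sawin \cite{Saw} uses essentially the same fields for the unit distance problem.

For a pro-$2$ group $G$, let $\mathrm d(G)$ and $\mathrm r(G)$ be its generator and relation ranks. We quote two classical results (see \cite[Chapters 7 and 11]{Koc}, and also \cite{ABG}).
\begin{itemize}
\item (Golod--Shafarevich, in the form of Gasch\"utz and Vinberg.) If $2\le\mathrm d(G)<\infty$ and $\mathrm r(G)\le\mathrm d(G)^2/4$, then $G$ is infinite.
\item (Shafarevich.) Let $S$ be a finite set of odd primes, and let $G_S$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside $S$. Then $\mathrm r(G_S)\le\mathrm d(G_S)+1$.
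\end{itemize}

\begin{proof}[Proof of Lemma \ref{lemma:tower}]
Let $S$ consist of the first $g$ primes congruent to $1$ modulo $4$. These are at most $Cg\log g<g^2$. The real quadratic fields unramified outside $S$ generate $\Q(\sqrt p:p\in S)$, so $\mathrm d(G_S)=g$. By the prime number theorem, we can choose $\lfloor g^2/8\rfloor$ primes in $[g^2,g^2\log g]$. Let $P\le g^{3g^2}$ be their product.

Let $G$ be the quotient of $G_S$ by the closed normal subgroup generated by the elements $\mathrm{Frob}_p^2$, $p\mid P$. These elements lie in the Frattini subgroup. Hence $\mathrm d(G)=g$ and $\mathrm r(G)\le g+1+g^2/8\le g^2/4$, so $G$ is infinite. It therefore has an open normal subgroup of index $d$, for each power of two $d$. Let $K$ be the corresponding field.

The field $K$ is totally real, unramified outside $S$, and tamely ramified at $S$. Thus $\Delta\le\prod_{p\in S}p^d\le\exp(Cdg\log g)$. Each $p\mid P$ is unramified with residue degree $1$ or $2$. It therefore lies below $d$ or $d/2$ prime ideals, of norm $p$ or $p^2$ respectively. This gives the stated bounds for $|V|$ and $q_v$.
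\end{proof}

\end{document}
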